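# Information theoretic limits of learning a mixture of many Gaussians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of the $K$ random centres of a Gaussian mixture in dimension $d$, when $K$ grows with $d$ and the noise is too strong for the samples to be clustered. For $K=d^{\theta}$, with $\theta>0$ not an integer and centres at a bounded distance in units of the noise, we prove a variational formula for the mutual information and obtain the exact asymptotic Bayes risk. The sample complexity is $\kappa K^2d$ with an explicit constant $\kappa$. This constant is piecewise constant in $\theta$, because the moments of order below $\theta+1$ have no effect at leading order. For $K=e^{Rd}$ we determine the exact exponent of the sample complexity at every rate and noise level, and show that the risk undergoes an all-or-nothing transition at this exponent. In both regimes this determines the cost of learning above channel capacity, which Romanov, Bendory and Ordentlich had shown to diverge relative to the labelled problem.

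## 1 Introduction

Recovering the components of a mixture from unlabelled data is a basic task in statistics and learning. When the components are far apart, one clusters the samples and averages each cluster. When they overlap, no sample can be attributed to its component, and the centres must be inferred from small deviations of the law of the data. The number of samples needed in this second situation is much less well understood.

In the worst case it is exponential in the number $K$ of components [3]. A separation of order $\sqrt{\ln K}$ is necessary and sufficient for polynomial sample complexity [4]. Generic centres in high dimension are easier: moment methods use polynomially many samples for $K\le d$ [5] and for $K$ polynomial in $d$ [6, 7], but without matching lower bounds. Sharp rates are available for bounded $K$ [8], and for a fixed model at vanishing signal-to-noise ratio [9].

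For random centres and fixed $K$, the mutual information is given by a replica formula, predicted in [10] and proved in [11]. Related formulas are known for matrices of slowly growing rank [12] and tensors of fixed rank [13]. The threshold for *clustering* with many components is known up to constants [14, 15].

The closest work is that of Romanov, Bendory and Ordentlich [2]. They view the centres as a random code for the Gaussian channel. Below capacity, they show that learning is about as easy as with labelled samples. Above capacity, they show that the ratio of the two sample complexities diverges, without determining its order. This leaves the question: *how many samples are needed to learn a random mixture above capacity?*

We answer it in two regimes.

- **Polynomially many components.** Let $K=d^{\theta+o(1)}$, with centres at a bounded distance in units of the noise. We compute the limits of the mutual information (Theorem 1) and of the Bayes risk (Theorem 2) for $n=\kappa K^2d$ samples.
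- **Exponentially many components.** Let $K=e^{Rd+o(d)}$, with fixed noise variance. We compute the exponent of the sample complexity (Theorem 3).

To our knowledge, no matching upper and lower bounds were known in either regime.

Our starting point is the work of Luneau, Macris and Barbier on sparse generalized linear models [1]. They showed that adaptive interpolation [16] can be carried through when the mutual information is subextensive, provided concentration is controlled at that smaller scale. They then obtained the optimal error by differentiating along side channels. We follow this plan. Here each sample involves one centre out of $K$, and the mutual information, of order $Kd$, is sublinear in $n$.

The new difficulty is that the overlap is a $K\times K$ matrix, possibly with $K\gg d$. We handle it by interpolating a Rényi divergence of order slightly above one, along a matrix-valued path chosen by maximization. Selecting contact points by maximization comes from the Hamilton–Jacobi approach [17], and small moments of the partition function are classical in spin glasses [18]. We also use a channel comparison in the spirit of [19], Gaussian localization [20], and the soft-covering bound of [21]. Theorem 3 does not use interpolation. It rests on the same observation about low-order moments as Theorem 1.

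Section 2 states the results and Section 3 describes the phase transitions. Section 4 outlines the interpolation. The appendices contain the complete proofs.

## 2 Problem setting and main results

### 2.1 The mixture model

Let $X\in\mathbb R^{K\times d}$ have i.i.d. rows $X_1,\dots,X_K$. We observe $Y^n=(Y_1,\dots,Y_n)$, where
$$Y_\mu=X_{\ell_\mu}+\sigma Z_\mu .$$
The labels $\ell_\mu$ are uniform on $\{1,\dots,K\}$, the $Z_\mu$ are $\mathcal N(0,I_d)$, and all are independent. As in [2], the Bayes risk is
$$\mathcal R_n=\inf_{\widehat X(Y^n)\in\mathbb R^{K\times d}}\ \frac1{Kd}\sum_{a=1}^K\mathbb E\min_b|X_a-\widehat X_b|^2 .$$
All limits are taken as $d\to\infty$.

### 2.2 Asymptotic mutual information and Bayes risk

We first make the following hypotheses.

- **(H1)** $X_a\sim\mathcal N(0,I_d)$, and $\sigma^2=d/s$ with $s>0$ fixed.
- **(H2)** $K=d^{\theta+o(1)}$, where $\theta>0$ is not an integer. Set $p=\lfloor\theta\rfloor+2$.
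- **(H3)** $n/(K^2d)\to\kappa\in(0,\infty)$.

Thus $p$ is the first order at which the moment tensor has more entries than the mixture has parameters. Define
$$\xi_\kappa(q)=\kappa\sum_{j\ge p}\frac{(sq)^j}{j!},\qquad 
i_{\rm RS}(q;\xi,r)=\frac{\xi(1)-\xi(q)+r(1-q)-q-\ln(1-q)}2 .$$

**Theorem 1 (Mutual information).** *Under (H1)–(H3),*
$$\lim\frac{I(X;Y^n)}{Kd}=\min_{0\le q<1}i_{\rm RS}(q;\xi_\kappa,0).$$

**Theorem 2 (Bayes risk).** *Under (H1)–(H3), if the minimizer $q^*$ in Theorem 1 is unique, then $\mathcal R_n\to1-q^*$.*

The minimum is concave in $\kappa$, and its derivative determines the minimizer. Uniqueness therefore holds for all but countably many $\kappa$. The proof also shows that Theorem 2 holds when true and estimated centres must be matched one-to-one.

### 2.3 Exponentially many components

Now let the centres be uniform on the sphere of radius $\sqrt d$, as in [2]. For $k,\tau>0$ set
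$$\Lambda(k)=\max_{|t|<1}\Big\{kt+\tfrac12\ln(1-t^2)\Big\},\qquad h(\tau)=(1+\tau)\ln(1+\tau)-\tau\ln\tau,$$
$$\mathcal J(k)=\tfrac12(\sigma^2k^2+\sigma^{-2}-1)-\ln(\sigma k)-\Lambda(k).$$
Let $\tau_R$ solve $h(\tau_R)=R$, and let $k_R=(2\tau_R+1)\sqrt{\tau_R(1+\tau_R)}$. Define
$$E_0(k)=\begin{cases}\displaystyle 2\int_0^{\tau_R}\operatorname{arsinh}\frac{u+1/2}{k}\,du,&k\le k_R,\\[2mm]
\displaystyle\max_{0\le\beta\le1}\big\{\beta R-\Lambda((1+\beta)k)+(1+\beta)\Lambda(k)\big\},&k>k_R,\end{cases}$$
and $E(R,\sigma)=\inf_{k>0}\{\mathcal J(k)+E_0(k)\}$.

**Theorem 3 (Sample complexity exponent).** *Fix $\sigma,R,\varepsilon>0$ and let $K=e^{Rd+o(d)}$.*

1. *If $n\le Ke^{d(E(R,\sigma)-\varepsilon)}$, then $\mathcal R_n\to e^{-2R}$, which is the risk attainable without data.*
2. *If $n\ge Ke^{d(E(R,\sigma)+\varepsilon)}$, then $\mathcal R_n\to0$.*

## 3 Phase transitions and the all-or-nothing phenomenon

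**Sample complexity.** In the setting of Theorem 2, $q^*$ is nondecreasing in $\kappa$, strictly increasing once it is positive, and tends to $1$. Every risk level in $(0,1)$ therefore costs $(\kappa+o(1))K^2d$ samples for an explicit $\kappa$. Labelled data would require order $Kd$. The risk leaves its trivial value $1$ at
$$\kappa_c=\inf_{0<q<1}\frac{-q-\ln(1-q)}{\sum_{j\ge p}(sq)^j/j!}.$$
This threshold depends on $\theta$ only through $\lfloor\theta\rfloor$.

**Order of the transition.** Comparing coefficients with $-q-\ln(1-q)=\sum_{j\ge2}q^j/j$ gives the following table.

| Regime | Threshold | Transition |
|---|---|---|
| $\theta<1$, $s\le2$ | $\kappa_c=s^{-2}$ | continuous |
| $\theta<1$, $s>2$ | $\kappa_c<s^{-2}$ | discontinuous |
| $\theta>1$ | $0<\kappa_c<\infty$ | discontinuous |

The value $s^{-2}$ is the usual spectral threshold of the sample covariance. The boundary $s=2$ agrees with the large-$K$ limit of the criterion $K>4+2\sqrt{n/d}$ predicted in [10].

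For large $s$ the transition becomes all-or-nothing. The ratio defining $\kappa_c$ is at least $se^{-s}$ for $q\le1-3s^{-1}\ln s$. It is at least $(1-o(1))e^{-s}\ln s$ for larger $q$, with asymptotic equality at $q=1-1/(s\ln s)$. Hence $\kappa_c\sim e^{-s}\ln s$, and the risk just above $\kappa_c$ tends to $0$.

**The exponent.** In Theorem 3, $k$ is the rescaled norm of a sample and $\mathcal J$ is its rate function. The term $E_0(k)$ measures how informative a sample of that norm is. For $k\le k_R$, the bottleneck is the first spherical harmonic degree whose dimension exceeds $K$. For $k>k_R$, the exponent is the soft-covering one.

The function $\mathcal J$ vanishes only at $k=\sqrt{1+\sigma^2}/\sigma^2$. Consequently $E(R,\sigma)>0$ exactly when $R>\frac12\ln(1+\sigma^{-2})$, the capacity threshold of [2]. The penalty above capacity is thus a power of $K$. As $\sigma\to\infty$, one has $E=2\tau_R\ln\sigma+O(1)$.

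**Further remarks.** Our estimators are not computationally efficient. We do not treat integer $\theta$, growing $s$ with polynomial $K$, or growth of $K$ between polynomial and exponential. Theorem 3 does not determine subexponential factors.

## 4 Overview of the proof of Theorem 1

**1. Gaussian channel.** Each sample is a weak observation, so the data can be replaced by Gaussian observations of the Hermite moments of the centres. Moments of order below $p$ carry $o(Kd)$ nats and are discarded.

**2. Interpolating estimation problem.** We exchange this channel for a linear side channel whose signal-to-noise ratio is a $K\times K$ matrix. At each time, this matrix maximizes a Rényi divergence minus a convex penalty.

**3. Controlling the remainder.** At the maximizer, the penalty bounds the curvature of the divergence in all sparse directions at once. This forces the overlap to concentrate on all small submatrices, which are the only ones that the channel sees. The remainder in the sum rule then has the required sign. The opposite bound reduces to a problem with one centre.

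## Appendix A. Proof of Theorem 1 by adaptive interpolation

Constants $c,C$ do not depend on $d$. Brackets $\langle\cdot\rangle$ denote posterior expectation, and $x,x'$ are independent posterior samples. For $K\times d$ matrices, $Q(x,y)=xy^{\mathsf T}/d$.

We use the I-MMSE identities [22]. For an observation $\sqrt z\,T(X)+Z$, the mutual information has $z$-derivative $\frac12\mathbb E\operatorname{Tr}\operatorname{Cov}(T)$, where the covariance is under the posterior. The derivative of $\mathbb E\operatorname{Tr}\operatorname{Cov}(T)$ is $-\mathbb E\|\operatorname{Cov}(T)\|_F^2$.

### A.1 Reduction to a Gaussian channel

Let $\mathrm{He}_\alpha$ be the orthonormal Hermite polynomials on $\mathbb R^d$, and set
$$\Gamma_j(u,v)=j!\,d^{-j}\sum_{|\alpha|=j}\mathrm{He}_\alpha(u)\mathrm{He}_\alpha(v).$$
With $t=u\cdot v/d$, Mehler's formula reads
$$\sum_j\Gamma_j(u,v)\frac{\zeta^j}{j!}=\Big(1-\frac{\zeta^2}{d^2}\Big)^{-d/2}\exp\frac{\zeta t-\zeta^2(|u|^2+|v|^2)/(2d^2)}{1-\zeta^2/d^2}.$$
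So $\Gamma_j-t^j$ is a polynomial in $t$, $|u|^2/d$, $|v|^2/d$ with coefficients $O(1/d)$.

Suppose $|u|^2,|v|^2\le2d$ and $|\zeta|\le\sqrt d$. The right side is then $\exp(\zeta t+O(|\zeta|^2/d))$. Cauchy's estimate and orthonormality give, for $j\ge1$,
$$|\Gamma_j-t^j|\le \frac Cd,\quad|\Gamma_j|\le C(|t|+d^{-1/2})^j,\quad\mathbb E\Gamma_j(X_1,v)=0,\quad\mathbb E\Gamma_j(X_1,v)^2\le Cd^{-j}.\tag{1}$$
Also $\gamma_j:=\mathbb E\Gamma_j(X_1,X_1)\to1$.

For a polynomial $\xi(q)=\sum_{j=p}^Jc_jq^j$ with $c_j\ge0$, let
$$T_\xi(x)=\Big(\sqrt{c_{|\alpha|}\,|\alpha|!\,d^{1-|\alpha|}}\ \sum_a\mathrm{He}_\alpha(x_a)\Big)_{p\le|\alpha|\le J}.$$
Define $W^\xi=T_\xi(X)+Z$ and $V^r=\sqrt r\,X+Z'$, with independent standard Gaussian noises.

**Proposition 1.** *For every such $\xi$ and every $r\ge0$,*
$$\frac{I(X;W^\xi,V^r)}{Kd}\to\min_qi_{\rm RS}(q;\xi,r).$$

Let $f_X$ be the density of one sample given $X$, relative to its marginal law $\nu$.

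**Lemma 1 (Gaussian equivalence).** *Let $\mathcal S$ be any observation conditionally independent of the samples and of $W^{\xi_J}$ given $X$, where $\xi_J$ is $\xi_\kappa$ truncated at degree $J$. Then*
$$I(X;Y_{n+1}\mid Y^n,\mathcal S)=\tfrac12\,\mathbb E\big\|f_X-\mathbb E[f_X\mid Y^n,\mathcal S]\big\|^2_{L^2(\nu)}+O(K^{-3/2}),\tag2$$
$$\limsup\frac{|I(X;Y^n,\mathcal S)-I(X;W^{\xi_J},\mathcal S)|}{Kd}\le\frac{\xi_\kappa(1)-\xi_J(1)}2.$$

*Proof.* Standardize a sample to $y\sim\mathcal N(0,I_d)$ and set $\rho^2=s/(d+s)$. Then
$$f_X(y)=\frac1K\sum_ag(X_a,y),\qquad g(u,y)=\sum_\alpha\rho^{|\alpha|}\mathrm{He}_\alpha(u)\mathrm{He}_\alpha(y).$$
For independent $u$ and $y$, we have $\mathbb Eg^4=(1-\rho^2)^{-3d/2}(1-9\rho^2)^{-d/2}\le C$. Given $y$, the summands are i.i.d. with mean one. Hence $\mathbb E\int(f_X-1)^4d\nu\le CK^{-2}$.

Let $\phi(v)=v\ln v-v+1$. Under any prior, one sample carries information $\mathbb E\int\phi(f_X)d\nu-\int\phi(\mathbb Ef_X)d\nu$. Apply this to the current posterior and use $|\phi(1+v)-v^2/2|\le|v|^3$. Jensen's inequality and the tower property give (2).

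An observation of $f_X-1\in L^2(\nu)$ in unit white noise satisfies the same expansion. By I-MMSE, its error is at most $\mathbb E\|f_X-1\|^4=O(K^{-2})$. Replacing the samples one at a time therefore changes the information by $O(nK^{-3/2})=o(Kd)$.

The resulting experiment observes $\sqrt n\rho^{|\alpha|}K^{-1}\sum_a\mathrm{He}_\alpha(X_a)$ in unit noise, for each $\alpha\neq0$. We split the coordinates by degree.

- Degrees below $p$ carry $O(d^{p-1}\ln n)=o(Kd)$ nats.
- Degrees above $J$ carry at most half their energy. This is $Kd(\xi_\kappa(1)-\xi_J(1)+o(1))/2$, since $\sum_\alpha\rho^{2|\alpha|}=(1+s/d)^d\to e^s$.
- The other degrees form $W^\xi$ with coefficients tending to $\kappa s^j/j!$. By I-MMSE, the normalized information is Lipschitz in these coefficients.

The chain rule concludes the proof. ∎

Theorem 1 follows from Lemma 1 and Proposition 1 on letting $J\to\infty$.

To prove Proposition 1, let $F$ be the Kullback–Leibler divergence of $(W^\xi,V^r)$ from pure noise. The mutual information equals $Kd(\xi(1)+r+o(1))/2-F$. We must therefore show that
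$$\frac F{Kd}\to\mathcal F(r):=\max_{0\le q<1}\frac{\xi(q)+rq+q+\ln(1-q)}2 .\tag3$$
We will use the identity
$$\varphi(r):=\frac{r-\ln(1+r)}2=\max_{0\le q<1}\frac{rq+q+\ln(1-q)}2 .\tag4$$

### A.2 The kernel on typical configurations

Fix $\theta'\in(4/5,1)$, with $\theta'>\theta$ if $p=2$. Set $D=\lceil d^{\theta'}\rceil$ and $\delta=d^{-2/5}$. For $v\in\mathbb R^K$, let $\|v\|_*$ be the largest Euclidean norm of at most $D$ of its entries.

If $p\ge3$, fix a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $[-1,1]$ and equals one outside $[-2,2]$. If $p=2$, take $\chi\equiv1$, and note that $K\le D$ in this case. Define
$$\Xi(A)=\sum_{a,b}\xi(A_{ab})\,\chi(A_{ab}/\delta).$$

**Lemma 2.** *There is a set $\mathcal G$ with $\mathbb P(X\notin\mathcal G)\le e^{-cd}$ such that the following hold.*

1. *For $x\in\mathcal G$, any submatrix of at most $2D$ rows has squared operator norm at most $3d/2$. Uniformly over $x,x'\in\mathcal G$,*
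$$T_\xi(x)\cdot T_\xi(x')=d\,\Xi(Q(x,x'))+o(Kd).$$
2. *If all rows of $A$ and $A'$ have $\|\cdot\|_*\le2$, then $|\Xi(A)-\Xi(A')|\le C\sum_a\|A_a-A'_a\|_*$. The same holds for columns.*
3. *For each $\varepsilon>0$ there is $M$ with the following property. If $q\succeq0$ and its principal submatrices of size at most $2D$ have norm at most $2$, then*
$$\Xi(q)\le\operatorname{Tr}\big[\xi(q\wedge2)+M(q-2)_+\big]+\varepsilon K .$$

*Proof.* 1. The operator norm bound follows from Gaussian singular value tails and a union bound, since $D\ln K=o(d)$.

Suppose $p\ge3$, and fix $p\le j\le J$ and $|v|^2\le2d$. Consider the independent variables
$$\Gamma_j(X_a,v)\,\big(1-\chi(X_a\cdot v/(d\delta))\big)\mathbf 1_{\{|X_a|^2\le2d\}}.$$
By (1), they are bounded by $Cd^{-6/5}$ and have variance at most $Cd^{-p}$. By Cauchy–Schwarz, their mean is $O(e^{-cd^{1/5}})$.

We have $K\le d^{p-1-c}$. So for small $c'>0$, Bernstein's inequality bounds their sum by $d^{-c'}$, except with probability $\exp(-d^{1+c''})$. The sum is polynomially Lipschitz in $v$. A net of size $e^{Cd\ln d}$ makes the bound uniform in $v$, and we include this event in $\mathcal G$.

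A vector with $\|\cdot\|_*\le2$ has at most $4\delta^{-2}\le D$ entries exceeding $\delta$ in absolute value. Thus, for every $p$, at most $D$ entries in each column of $Q(x,x')$ have $\chi\ne0$. Replacing $\Gamma_j$ by $t^j$ on these entries costs $O(D/d)=o(1)$ per column.

2. At most $2D$ entries of a row contribute to the difference. On $[-2,2]$, the derivative of $\xi(t)\chi(t/\delta)$ is at most $C|t|$ in absolute value. Apply Cauchy–Schwarz.

3. Write $q'=q\wedge2$ and $q''=(q-2)_+$. Both lie between $0$ and $q$. If $A\succeq0$, then $\sum_bA_{ab}^2\le\|A\|A_{aa}$. Applying this to principal submatrices gives $\|q_a\|_*,\|q'_a\|_*\le2$ and $\|q''_a\|_*^2\le2q''_{aa}$. By part 2,
$$\Xi(q)\le\Xi(q')+C\sum_a\sqrt{q''_{aa}}\le\Xi(q')+\varepsilon K+M\operatorname{Tr}q''.$$
Finally, for $j\ge2$ we have $\sum_{a,b}|q'_{ab}|^j\le\sum_a((q'^2)_{aa})^{j/2}\le\operatorname{Tr}q'^j$. ∎

The next lemma says that a weak side observation determines a centre along a small set of directions.

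**Lemma 3.** *Let $\mathcal D$ be data, and let $y$ be conditionally independent of $X$ given $\mathcal D$. Let $V$ be either $\sqrt z\,X_a+Z_a$ or the whole matrix $\sqrt z\,X+Z$, with fresh noise. For any seminorm $N$ on $\mathbb R^d$ depending on $(\mathcal D,y)$,*
$$\mathbb E\,N\big(X_a-\mathbb E[X_a\mid\mathcal D,V]\big)^2\le\frac4z\,\mathbb E\,N(Z_a)^2 .$$

*Proof.* The vector inside $N$ equals $z^{-1/2}(\mathbb E[Z_a\mid\mathcal D,V,y]-Z_a)$. Use Jensen's inequality. ∎

### A.3 Interpolating estimation problem

In Sections A.3 to A.5 the prior is conditioned on $\mathcal G$. By convexity of the divergence, the original $F$ exceeds the conditioned one by at most $o(1)$. It suffices to prove the upper bound in (3) for $r>0$, since $F$ is nondecreasing in $r$ and $\mathcal F$ is continuous.

For $t\in[0,1]$ and a $K\times K$ matrix $B\succeq0$, consider the data
$$\mathcal D=\big(\sqrt t\,T_\xi(X)+Z,\ B^{1/2}X+Z'\big).$$
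Let $\mathcal Z$ be their likelihood ratio against pure noise, and put $m=\langle x\rangle$. Set
$$\lambda=d^{-(1-\theta')/3},\qquad G(t,B)=\lambda^{-1}\ln\mathbb E\,\mathcal Z^\lambda .$$
This is the Rényi divergence of order $1+\lambda$. It dominates the Kullback–Leibler divergence and is nondecreasing in $B$.

Write $\mathbb E_\lambda$ for expectation tilted by $\mathcal Z^\lambda$. The tilt depends only on $\mathcal D$, so it leaves the posterior unchanged. Under pure noise, $\mathcal Z$ is a martingale in each signal-to-noise ratio. Itô's formula for $\mathcal Z^{1+\lambda}$ gives
$$\partial_tG=\frac{1+\lambda}2\,\mathbb E_\lambda\langle T_\xi(x)\cdot T_\xi(x')\rangle,\qquad\nabla_BG=\frac{1+\lambda}2\,\mathbb E_\lambda\,mm^{\mathsf T}.\tag5$$

Fix $\varepsilon\in(0,1)$, and take $M$ from Lemma 2. Choose a convex $C^2$ function $H_0$ on $[0,\infty)$ that equals $\xi$ on $[0,1]$, is affine on $[2,\infty)$, and dominates $\xi(u\wedge2)+M(u-2)_+$. Define
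$$H(u)=H_0(u)+\varepsilon(u-\ln(1+u)),\qquad\mathcal L(v)=\sup_{u\ge0}\{uv-H(u)\}.$$
The derivative $H'$ maps $[0,\infty)$ onto a bounded interval $[0,v_{\max})$. The function $\mathcal L$ is $C^1$ below $v_{\max}$, vanishes for $v\le0$, and diverges at $v_{\max}$. For $0\le v'<v<v_{\max}$, its derivative $\mathsf u=\mathcal L'$ satisfies
$$\frac{\mathsf u(v)-\mathsf u(v')}{v-v'}\le\frac{(1+\mathsf u(v))(1+\mathsf u(v'))}{\varepsilon}.\tag6$$

With $\bar t=1-t+\varepsilon$, define
$$P(t,U)=\frac d2\,\bar t\operatorname{Tr}\mathcal L(U/\bar t),\qquad\Psi(t)=\max_{U\succeq-rI}\{G(t,rI+U)-P(t,U)\}.$$
Replacing $U$ by its positive part leaves $P$ unchanged and does not decrease $G$. There is therefore a maximizer $U_t\succeq0$, which is an interior point. This is our adaptive path. At $U_t$, the first-order condition and the Legendre relation give
$$q:=\mathsf u(U_t/\bar t)=(1+\lambda)\mathbb E_\lambda Q(m,m),\qquad\partial_tP=\frac d2\operatorname{Tr}H(q).\tag7$$
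The matrix $m$ is an average of elements of $\mathcal G$. So for large $d$, $q$ satisfies the hypothesis of Lemma 2(3).

### A.4 Overlap concentration

**Proposition 2.** *At $B=rI+U_t$, uniformly in $t$,*
$$\mathbb E_\lambda\langle\Xi(Q(x,x'))\rangle=\Xi(q)+o(K).$$

*Proof.* **Curvature of the penalty.** Let $w$ be a unit vector with at most $2D$ nonzero entries, and set
$$N(z)=1+w^{\mathsf T}\mathsf u\big((U_t+zww^{\mathsf T})/\bar t\,\big)w .$$
Then $N(0)\le3$. The divided-difference formula for the derivative of a matrix function, together with (6), gives $N'\le N^2/\varepsilon^2$.

Hence $N(z)\le6$ and $N(z)-N(0)\le36z/\varepsilon^2$ for $z\le\lambda\le\varepsilon^2/6$. The $z$-derivative of $P$ along this segment is $d(N-1)/2$. It is bounded, so the segment stays in the domain of $P$. By maximality of $U_t$,
$$G(t,B+\lambda ww^{\mathsf T})-G(t,B)\le\frac d2\Big(\lambda\,w^{\mathsf T}qw+\frac{18\lambda^2}{\varepsilon^2}\Big).\tag8$$

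**An exponential moment.** Increasing $B$ by $zww^{\mathsf T}$ amounts to a further observation of $X^{\mathsf T}w$. Let $m^{(z)}$ be the new posterior mean, which is a martingale in $z$. By I-MMSE, the conditional expectation given $\mathcal D$ of the increase of $\ln\mathcal Z$ up to $z=\lambda$ is
$$\tfrac12\big(\lambda|m^{\mathsf T}w|^2+\mathcal E_w\big),\qquad\mathcal E_w=\int_0^\lambda\mathbb E\big[|(m^{(z)}-m)^{\mathsf T}w|^2\,\big|\,\mathcal D\big]dz .$$
Put $A=Q(m,m)-q$. The conditional Jensen inequality and (8) yield
$$\ln\mathbb E_\lambda\exp\Big(\frac\lambda2\big[\lambda d\,w^{\mathsf T}Aw+\mathcal E_w\big]\Big)\le\frac{9\lambda^3d}{\varepsilon^2}.\tag9$$

**Fluctuations of the posterior mean.** Let $\Delta=\sup_w(w^{\mathsf T}Aw)_+$, the supremum being over sparse unit vectors as above. Apply (9) on a net of mesh $1/d$ and size $e^{CD\ln d}$. This gives
$$\mathbb E_\lambda\Delta\le C\Big(\frac{D\ln d}{\lambda^2d}+\frac\lambda{\varepsilon^2}+\frac1d\Big)=o(1).$$
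Every principal submatrix of $\Delta I-A$ of size at most $D+1$ is positive semidefinite and has bounded norm. Therefore
$$\|A_a\|_*\le\Delta+C\sqrt{\Delta-A_{aa}} .$$
By (7), $\mathbb E_\lambda A_{aa}=O(\lambda)$. Thus $\mathbb E_\lambda\|A_a\|_*=o(1)$, uniformly in $a$.

**Fluctuations under the posterior.** Take for $w$ the $a$-th basis vector in (9). Jensen's inequality gives $\mathbb E_\lambda\mathcal E_w=O(\lambda^2d)$. The integrand defining $\mathcal E_w$ is nondecreasing in $z$, so
$$\mathbb E_\lambda|m_a^{(\lambda/2)}-m_a|^2=O(\lambda d).$$
Let $y$ be either $m$ or an independent posterior sample. Apply Lemma 3 to the seminorm $v\mapsto\|yv/d\|_*$, which is at most $C|v|/\sqrt d$. Combining with the previous bound,
$$\mathbb E_\lambda\big\|y(X_a-m_a)/d\big\|_*^2\le C\Big(\frac{D\ln K}{\lambda d}+\lambda\Big)=o(1).$$

Now use Lemma 2(2) three times: by rows to pass from $Q(x,x')$ to $Q(m,x')$, by columns to reach $Q(m,m)$, and by rows to reach $q$. ∎

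### A.5 Sum rule and upper bound

For $t'<t$, the matrix $U_t$ is admissible at time $t'$. The upper left derivative of $\Psi$ at $t$ is therefore at most $\partial_t(G-P)$ evaluated at $U_t$. By (5), (7), Proposition 2 and Lemma 2,
$$\partial_t(G-P)=\frac d2\big(\Xi(q)-\operatorname{Tr}H(q)+o(K)\big)\le\Big(\frac\varepsilon2+o(1)\Big)Kd .$$
The function $\Psi$ is continuous, as one sees by maximizing over $U/\bar t$ instead of $U$. Integrating gives
$$G(1,rI)\le\Psi(1)\le\Psi(0)+(\varepsilon/2+o(1))Kd.\tag{10}$$

At $t=0$, the likelihood ratio is at most $1/\mathbb P(\mathcal G)$ times the one for the Gaussian prior. The Rényi divergence of $\mathcal N(0,1+b)$ from $\mathcal N(0,1)$ is
$$-\tfrac12\ln(1+b)-\tfrac1{2\lambda}\ln(1-\lambda b)=\varphi(b)+O(\lambda)$$
for bounded $b$. The eigenvalues of $U_0$ are at most $2v_{\max}$, so $G(0,B)\le d\operatorname{Tr}\varphi(B)+o(Kd)$ at $B=rI+U_0$.

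Using (4) and $uv-\mathcal L(v)\le H(u)$ on each eigenvalue,
$$\frac{\Psi(0)}{Kd}\le\max_{0\le u<1}\frac{(1+\varepsilon)H(u)+ru+u+\ln(1-u)}2+o(1).$$
On $[0,1]$ we have $H\le\xi+\varepsilon$. Letting $\varepsilon\to0$ in (10) proves $\limsup F/(Kd)\le\mathcal F(r)$.

### A.6 Matching lower bound

We return to the Gaussian prior. Since the centres are independent,
$$I(X;W^\xi,V^r)\le\sum_aI\big(X_a;W^\xi,V^r\mid(X_b)_{b\ne a}\big).$$
The features are centred, so their energies add. It follows that $F\ge KF_1(1,r)$, where $F_1(t,r)$ is the divergence for a single centre with features $\sqrt t\,T_\xi$ and side channel $r$.

Fix $q\in[0,1)$ and $\varepsilon>0$. For $u\in[0,\varepsilon]$, follow the path $t\mapsto(t,\ r+u+(1-t)\xi'(q))$. Write $Q=x\cdot x'/d$. The derivative of $F_1$ along the path is
$$\frac d2\,\mathbb E\langle\xi(Q)-\xi'(q)Q\rangle+O(1).$$

Let $\Sigma$ be the posterior covariance. By I-MMSE, $\int_0^\varepsilon\mathbb E\|\Sigma\|_F^2\,du\le d$. Moreover,
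$$\big\langle(Q-|m|^2/d)^2\big\rangle=d^{-2}\big(\|\Sigma\|_F^2+2m^{\mathsf T}\Sigma m\big).$$
The expectation of this quantity vanishes on average over $u$, and all moments of $Q$ are bounded. We may therefore replace $Q$ by $|m|^2/d\ge0$.

Convexity of $\xi$ on $[0,\infty)$ then bounds the averaged derivative below by $\frac d2(\xi(q)-q\xi'(q)-o(1))$. Since $F_1(0,b)=d\varphi(b)$, identity (4) gives
$$\frac{F_1(1,r+\varepsilon)}d\ge\varphi(r+\xi'(q))+\frac{\xi(q)-q\xi'(q)}2-o(1)\ge\frac{\xi(q)+rq+q+\ln(1-q)}2-o(1).$$
The left side is $\frac12$-Lipschitz in $r$. Letting $\varepsilon\to0$ proves (3), and hence Proposition 1. ∎

## Appendix B. Asymptotic Bayes risk: proof of Theorem 2

### B.1 Overlaps from side channels

Let $m=\mathbb E[X\mid Y^n,V^r]$, and let $x$ be a sample from the same posterior. Define
$$O_j(r)=\frac1K\,\mathbb E\sum_{a,b}\Gamma_j(X_a,x_b).$$
For $j\ge p$ and $r,\tau\ge0$, Lemma 1 and Proposition 1 give
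$$\frac{I(X;Y^n,V^r,W^{\tau q^j})}{Kd}\to\min_qi_{\rm RS}(q;\xi_\kappa+\tau q^j,r).$$
The left side is concave in $r$, $\tau$ and $n$. At $\tau=0$, its derivatives in $r$ and $\tau$ are $\frac12(1-\mathbb E|m_1|^2/d)$ and $\frac12(\gamma_j-O_j(r))$.

Let $q_-(r)$ and $q_+(r)$ be the smallest and largest minimizers at $\tau=0$. Both tend to $q^*$ as $r\to0$. Comparing derivatives with difference quotients yields
$$q_-(r)-o(1)\le\frac{\mathbb E|m_1|^2}d\le q_+(r)+o(1)\quad(r>0),\qquad O_j(r)\le q_+(r)^j+o(1)\quad(r\geq 0).\tag{11}$$

Now take $r=0$. Concavity in $n$ and Theorem 1 show that
$$\frac n{Kd}\,I(X;Y_{n+1}\mid Y^n)\le\frac{\xi_\kappa(1)-\xi_\kappa(q^*)}2+o(1).$$
Expand (2) by Hermite degree. The left side equals
$$\frac12\sum_{j\ge1}\frac n{K^2d}\frac{(\rho^2d)^j}{j!}\big(\gamma_j-O_j(0)\big)+o(1).$$
All terms are nonnegative. By (11), the terms with $j\ge p$ already exhaust the upper bound. Consequently
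$$O_j(0)\to(q^*)^j\qquad\text{for every }j\ge p.\tag{12}$$

### B.2 Lower bound on the risk

Let $\widehat X(Y^n)$ be any estimator, and let $u_b$ be a unit vector spanning a line that contains $\widehat X_b$. Then
$$\min_b|X_a-\widehat X_b|^2\ge|X_a|^2-\Big(|m_a|+\max_b|(X_a-m_a)\cdot u_b|\Big)^2 .$$
By Lemma 3, the maximum has second moment $O(r^{-1}\ln K)=o(d)$. Hence $\liminf\mathcal R_n\ge1-q_+(r)$. Let $r\to0$.

### B.3 An optimal estimator

If $q^*=0$, use $\widehat X=0$. Otherwise draw $x$ from the posterior given $Y^n$, and simulate $V'=\sqrt r\,x+Z'$. Output $m'$, the posterior mean of the model with side channel evaluated at $(Y^n,V')$.

For the analysis, let $m$ be the same function evaluated at $(Y^n,V^r)$. The pairs $(X,V^r)$ and $(x,V')$ are i.i.d. given $Y^n$. Below, $o(1)$ refers to $d\to\infty$ followed by $r\to0$.

Choose an even $j\ge p$ so large that $K\delta^j\to0$. By Lemma 2(1), in $O_j$, $O_{j+1}$ and $O_{j+2}$ we may replace each kernel by the corresponding power of the overlap. With $Q=Q(X,x)$, (12) gives
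$$\frac1K\,\mathbb E\sum_{a,b}Q_{ab}^j\to(q^*)^j,\qquad\frac1K\,\mathbb E\sum_{a,b}Q_{ab}^j(Q_{ab}-q^*)^2\to0 .$$
Fix a small $\eta>0$, and call $(a,b)$ *close* if $|Q_{ab}-q^*|\le\eta$. The expected number of close pairs is at least $K(1-O(\eta)-o(1))$. When $X,x\in\mathcal G$, each row and each column contains a bounded number of them.

Next, (11) and Jensen's inequality give
$$\frac1K\,\mathbb E\sum_{a,b}Q(m,m)_{ab}^j\le(q^*)^j+o(1),\qquad\mathbb E\,Q(m,m)_{11}=q^*+o(1).$$
The function $t\mapsto t^j$ is nonnegative and strictly convex. So all but an expected $o(K)$ indices $a$ satisfy
$$|Q(m,m)_{aa}-q^*|\le\eta,\qquad\max_{b\ne a}|Q(m,m)_{ab}|\le\eta.\tag{13}$$
The same holds for $m'$. By Lemma 3, all but an expected $o(K)$ rows $a$ and columns $b$ also satisfy, respectively,
$$\max_{b'}|(X_a-m_a)\cdot x_{b'}|\le\eta d,\qquad\max_{a'}\big(|m_{a'}\cdot(x_b-m'_b)|+|X_{a'}\cdot(x_b-m_b')|\big)\le\eta d.$$
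Discard the exceptional rows and columns. This removes an expected $o(K)$ close pairs.

Each remaining close pair has $m_a\cdot m_b'\ge(q^*-3\eta)d$, and hence $|m_a-m_b'|^2\le8\eta d$. For small $\eta$, two such pairs sharing a row or a column would contradict (13). They therefore form a matching of expected size at least $K(1-O(\eta)-o(1))$. On this matching,
$$|X_a-m_b'|^2\le|X_a|^2-q^*d+O(\eta d).$$
Complete the matching arbitrarily. By Cauchy–Schwarz, the other pairs contribute $O(\sqrt\eta)+o(1)$ to the risk. Letting $\eta\to0$ gives $\limsup\mathcal R_n\le1-q^*$. ∎

## Appendix C. Proof of Theorem 3

### C.1 Reduction to the sphere

Write $x_a=X_a/\sqrt d$. For a sample $Y$, let $k=|Y|/(\sigma^2\sqrt d)$ and $\omega=Y/|Y|$. The variable $k$ is independent of $X$. Integrals and norms below refer to the uniform probability on the unit sphere.

Given $k$, the direction $\omega$ has density
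$$f=\frac1K\sum_ag_{x_a},\qquad g_x(\omega)=\frac{e^{dk\,x\cdot\omega}}{A(dk)},$$
where $A$ is the normalization. By Laplace's method, $A(dk)=e^{d\Lambda(k)+o(d)}$, and $k$ has density $e^{-d\mathcal J(k)+o(d)}$. These and the following estimates are uniform on compact subsets of $(0,\infty)$.

Let $t(k)=\Lambda'(k)$, which solves $t/(1-t^2)=k$. Set
$$\mathcal C(k)=kt(k)-\Lambda(k)=-\tfrac12\ln(1-t(k)^2).$$

We use standard facts on spherical harmonics [23]. Let $\Pi_l$ be the projection on degree $l$, which has dimension $N_l=e^{dh(l/d)+o(d)}$. The zonal harmonic $G_l$, normalized by $G_l(1)=1$, is positive definite and satisfies $|G_l|\le1$ and $\|G_l\|^2=1/N_l$. Also $\|\Pi_{\le j}v\|_\infty^2\le N_{\le j}\|v\|^2$.

Convolution with $g$ multiplies degree $l$ by the Bessel ratio $\mu_l=I_{l+d/2-1}(dk)/I_{d/2-1}(dk)$. Amos's inequalities [24] state that
$$e^{-\operatorname{arsinh}((\nu+1)/z)}\le \frac{I_{\nu+1}(z)}{I_\nu(z)}\le e^{-\operatorname{arsinh}(\nu/z)}.$$
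They give
$$\|\Pi_lg\|^2=N_l\mu_l^2=e^{d\psi_k(l/d)+o(d)},\qquad\psi_k(\tau)=h(\tau)-2\int_0^\tau\operatorname{arsinh}\frac{u+1/2}k\,du,\tag{14}$$
for $l=O(d)$, with geometric decay for $l\ge Cd$. The function $\psi_k$ is strictly concave. Its maximizer solves $(2\tau+1)\sqrt{\tau(1+\tau)}=k$, so it exceeds $\tau_R$ exactly when $k>k_R$.

### C.2 Lower bound

Take $j=\lfloor\tau d\rfloor$ with $\tau$ slightly below $\tau_R$. Let $\mathcal M$ list the empirical means over the centres of an orthonormal basis of degrees at most $j$, rounded to multiples of $e^{-d^2}$. Its entropy is $O(d^2N_{\le j})=o(K)$. The samples are conditionally i.i.d., so
$$I(X;Y^n)\le o(K)+n\,I(X;Y_1\mid\mathcal M).\tag{15}$$
We bound the last information for each value of $k$.

*Case $k>k_R$.* Use the uniform reference density and average over the other centres by Jensen's inequality. With $\omega\sim g_{x_1}$ and $\beta\in[1/d,1]$, the information is at most
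$$\mathbb E\ln\Big(1+\frac{g_{x_1}(\omega)}K\Big)\le\frac{A((1+\beta)dk)}{\beta K^\beta A(dk)^{1+\beta}}.$$
Optimizing over $\beta$ gives $e^{-dE_0(k)+o(d)}$.

*Case $k\le k_R$.* Here $\mathcal C(k)\le\mathcal C(k_R)<\mathcal C(2k_R)=\ln(1+2\tau_R)\le R$. So for small $c>0$, truncating $g_{x_a}(\omega)$ at $Ke^{-cd}$ preserves a fraction $1-o(1)$ of its mean. Bernstein's inequality gives $\mathbb P(f(\omega)<1/2)\le\exp(-e^{c'd})$ for each $\omega$.

Let $\bar f=\mathbb E[f\mid\mathcal M]$. The event $\bar f(\omega)<1/4$ has at most twice this probability. Its contribution is negligible, because $f$ and $\bar f$ lie between $e^{-2dk}$ and $e^{2dk}$. The information is therefore at most
$$\mathbb E\int\frac{(f-\bar f)^2}{\bar f}\le4\,\mathbb E\|f-\bar f\|^2+e^{-d^2}\le\frac4K\sum_{l>j}N_l\mu_l^2+2e^{-d^2}.$$
The last step holds because $\mathcal M$ determines $\Pi_{\le j}f$ up to rounding, and $\bar f$ is the best approximation of $f$ given $\mathcal M$. By (14), the bound is at most $e^{-d(E_0(k)-\varepsilon/3)}$ when $\tau$ is close to $\tau_R$.

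For every $k$, the information is at most $2dk$. Values of $k$ outside a large compact set thus contribute an arbitrarily small exponential. Averaging over $k$ gives $I(X;Y_1\mid\mathcal M)\le e^{-d(E-\varepsilon/2)}$. Under the hypothesis of part 1, (15) yields
$$\sum_aI(X_a;Y^n)\le I(X;Y^n)=o(K).$$

Fix $\Delta<e^{-2R}$. Any fixed list of $K$ points comes within squared distance $\Delta d$ of an independent centre with probability at most $K\Delta^{d/2}e^{o(d)}\le e^{-cd}$. By Fano's inequality, an estimator does so for $X_a$ with probability at most $(I(X_a;Y^n)+\ln2)/(cd)$. Hence $\liminf\mathcal R_n\ge e^{-2R}$.

A list of independent uniform points of squared norm $(1-e^{-2R})d$ attains this value. This proves part 1.

### C.3 Upper bound

Choose $k$ with $\mathcal J(k)+E_0(k)\le E+\varepsilon/4$, and keep the samples whose rescaled norm lies in $[k,k+1/d]$. With high probability there are at least $n'=Ke^{d(E_0(k)+\varepsilon/2)}$ of them. Replace $g$ by its average over this window, which changes none of the estimates above.

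For a zonal test function $w_y(\omega)=w(y\cdot\omega)$, define its response $\varkappa(x\cdot y)=\int w_yg_x$, and put $S=\varkappa(1)$.

**Lemma 4.** *There is a mean-zero $w$ with $\|w\|_\infty\le e^{Cd}$ and $S\ge e^{-Cd}$ such that, for every small $\delta>0$ and some $c>0$:*

1. *$|\varkappa(t)|\le e^{-cd}S$ for $|t|\le1-\delta$, and $\varkappa(t)\le S/10$ for $t\le0$;*
2. *$K\int\varkappa(x\cdot y)^2\,\mathbf 1_{\{|x\cdot y|\le1-\delta\}}\,dx\le e^{-cd}S^2$;*
3. *$\mathcal V:=\|w\|^2+K^{-1}\max_x\int w_y^2g_x\le K^{-1}S^2e^{d(E_0(k)+\varepsilon/4)}$.*

*Proof.* **Case $k\le k_R$.** Take $w=G_l$, with $l$ odd and $l/d$ slightly above $\tau_R$. Then $\varkappa=\mu_lG_l$. Part 2 follows from $K/N_l\le e^{-cd}$. Part 3 follows from $\mathcal V\le2/K$ and (14).

Laplace's formula states that $G_l(t)=\mathbb E(t+i\sqrt{1-t^2}\,\zeta)^l$, where $\zeta$ is a coordinate of a uniform point of $S^{d-2}$. Splitting at $|\zeta|=1/2$ gives the exponential bound in part 1.

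For $t\in[0,1]$, apply positive definiteness to $d$ unit vectors with pairwise inner product $t$. This gives $G_l(t)\ge-1/(d-1)$. Since $l$ is odd, the second bound in part 1 follows.

**Spherical caps.** Suppose now that $k>k_R$. For $\beta>0$, let $t_\beta=t((1+\beta)k)$, and let $v_y$ be the indicator of $\{y\cdot\omega\ge t_\beta\}$. Denote its mass by $m_0$, its response by $\varkappa_0$, and set $S_0=\varkappa_0(1)$. Laplace's method gives
$$m_0=(1-t_\beta^2)^{d/2}e^{o(d)},\qquad S_0=m_0\,e^{d(kt_\beta-\Lambda(k))+o(d)}.$$
The Chernoff bound
$$\varkappa_0(x\cdot y)\le e^{-\beta dkt_\beta+o(d)}\,\frac{A(dk|x+\beta y|)}{A(dk)}$$
has the exponent of $S_0$ at $x=y$. Therefore $\varkappa_0\le e^{o(d)}S_0$ everywhere, and $\varkappa_0(t)\le e^{-cd}S_0$ for $t\le1-\delta$.

Let $\beta^*$ be the maximizer in the definition of $E_0(k)$. The derivative of the maximized expression is $R-kt_\beta+\Lambda(k)$.

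**Case $\beta^*<1$.** Take $\beta$ slightly above $\beta^*$, and $w=v-m_0$. Then $Km_0\le e^{-cd}S_0$. The exponent of $S\sim S_0$ is arbitrarily close to $-E_0(k)$.

Part 1 follows from the cap bounds. Part 2 follows from these bounds and $\int\varkappa_0=m_0$. Part 3 follows from $\mathcal V\le e^{o(d)}S/K$.

**Case $\beta^*=1$.** Take $\beta=1$ and $w=v-\Pi_{\le j}v$. Here $j/d$ lies slightly above $\tau_R$ and below the maximizer of $\psi_k$. We have
$$S_0=e^{o(d)}\|v\|\|g\|,\qquad S_0\le e^{o(d)}Km_0,\qquad\|g\|^2=Ke^{-dE_0(k)+o(d)}.$$
By (14), $|\varkappa-\varkappa_0|\le\|v\|\|\Pi_{\le j}g\|\le e^{-cd}S_0$, which gives part 1. Next,
$$\|\varkappa\|^2\le\|v\|^2\max_{l>j}\mu_l^2\le\|v\|^2\|g\|^2/N_j,$$
which gives part 2. Finally, $\int w_y^2g_x\le2e^{o(d)}S_0+2N_{\le j}m_0$. Hence $\mathcal V\le e^{\varepsilon d/8}m_0$ when $j/d$ is close to $\tau_R$, and part 3 follows. ∎

Take a net of the sphere with mesh $e^{-d^2}$ and size at most $e^{2d^3}$, and fix a small $\delta$. With high probability, the following hold simultaneously for all net points $y$.

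*Separation.* Distinct centres satisfy $|x_a\cdot x_b|\le1-100\delta$, by a union bound. So at most one centre has $|y\cdot x_a|>1-\delta$.

*Interference.* The sum of $\varkappa(y\cdot x_a)$ over centres with $|y\cdot x_a|\le1-\delta$ is at most $S/10$ in absolute value. Since $\varkappa$ has mean zero, the expectation of this sum is at most $Ke^{Cd}(2\delta)^{d/2}e^{o(d)}=o(S)$ in absolute value. By Lemma 4(1)–(2) and Bernstein's inequality, a deviation of order $S$ has probability at most $\exp(-e^{c'd})$.

*Variance.* We have $\int w_y^2f\le d^4\mathcal V$. Indeed, this is a sum of independent terms in $[0,\mathcal V]$ with total mean at most $\mathcal V$, so the bound fails with probability $O(e^{-d^4})$.

*Estimation.* Split the retained samples into $d^4$ blocks, and take the median of the block means of $Kw_y(\omega)$. By Chebyshev's inequality and a binomial tail bound, this estimates $\sum_a\varkappa(y\cdot x_a)$ within
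$$CKd^4\sqrt{\mathcal V/n'}=o(S),$$
except with probability $e^{-cd^4}$. The equality uses Lemma 4(3).

Keep the net points whose estimate exceeds $S/2$. Each of them has inner product above $1-\delta$ with some centre. Conversely, the net point nearest to any centre is kept, because its response is within $\|w\|_\infty\,O(d\,e^{-d^2})=o(S)$ of $S$.

By separation, the kept points form $K$ well-separated groups. Choose one point in each group and multiply it by $\sqrt d$. Every centre is then recovered within squared distance $2\delta d$. The loss is bounded on the failure event and $\delta$ is arbitrary, which proves part 2. ∎

## References

1. C. Luneau, N. Macris, J. Barbier. Information theoretic limits of learning a sparse rule. arXiv:2006.11313, 2020.
2. E. Romanov, T. Bendory, O. Ordentlich. On the role of channel capacity in learning Gaussian mixture models. COLT, 2022.
3. A. Moitra, G. Valiant. Settling the polynomial learnability of mixtures of Gaussians. FOCS, 2010.
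4. O. Regev, A. Vijayaraghavan. On learning mixtures of well-separated Gaussians. FOCS, 2017.
5. D. Hsu, S. Kakade. Learning mixtures of spherical Gaussians: moment methods and spectral decompositions. ITCS, 2013.
6. J. Anderson, M. Belkin, N. Goyal, L. Rademacher, J. Voss. The more, the merrier: the blessing of dimensionality for learning large Gaussian mixtures. COLT, 2014.
7. A. Bhaskara, M. Charikar, A. Moitra, A. Vijayaraghavan. Smoothed analysis of tensor decompositions. STOC, 2014.
8. N. Doss, Y. Wu, P. Yang, H. Zhou. Optimal estimation of high-dimensional Gaussian location mixtures. Ann. Statist., 2023.
9. A. Balanov, T. Bendory, D. Edidin. The generalized method of moments is (almost) statistically efficient in low-SNR Gaussian latent-variable models. arXiv:2605.30095, 2026.
10. T. Lesieur, C. De Bacco, J. Banks, F. Krzakala, C. Moore, L. Zdeborová. Phase transitions and optimal algorithms in high-dimensional Gaussian mixture clustering. Allerton, 2016.
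11. L. Miolane. Fundamental limits of low-rank matrix estimation: the non-symmetric case. arXiv:1702.00473, 2017.
12. J. Barbier, J. Ko, A. Rahman. A multiscale cavity method for sublinear-rank symmetric matrix factorization. Preprint, 2024.
13. R. H. Morsi, A. Rahman. Equivalence of fixed-rank and rank-one even-order symmetric tensor factorization. arXiv:2609.06971, 2026.
14. J. Banks, C. Moore, R. Vershynin, N. Verzelen, J. Xu. Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. IEEE Trans. Inf. Theory, 2018.
15. B. Even, C. Giraud, N. Verzelen. Computation-information gap in high-dimensional clustering. COLT, 2024.
16. J. Barbier, N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. Probab. Theory Related Fields, 2019.
17. T. Dominguez, J.-C. Mourrat. *Statistical Mechanics of Mean-Field Disordered Systems: A Hamilton–Jacobi Approach.* EMS Press, 2024.
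18. M. Talagrand. Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. J. Stat. Phys., 2007.
19. Y. Deshpande, E. Abbe, A. Montanari. Asymptotic mutual information for the balanced binary stochastic block model. Inf. Inference, 2017.
20. R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. Probab. Theory Related Fields, 2020.
21. M. Hayashi. General nonasymptotic and asymptotic formulas in channel resolvability and identification capacity and their application to the wiretap channel. IEEE Trans. Inf. Theory, 2006.
22. D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. IEEE Trans. Inf. Theory, 2005.
23. K. Atkinson, W. Han. *Spherical Harmonics and Approximations on the Unit Sphere.* Springer, 2012.
24. D. E. Amos. Computation of modified Bessel functions and their ratios. Math. Comp., 1974.
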